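\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Standing assumptions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
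\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\sm}{\wedge}

\begin{document}

\title[Ring spectra and DGAs with Frobenius]{Ring spectra are differential graded algebras with Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract:
We construct an integral, multiplicative algebraic model for stable homotopy theory. Bounded below spectra are equivalent, as a symmetric monoidal $\infty$-category, to bounded below chain complexes of abelian groups with a Frobenius structure. Such a structure is a coherent system of Tate diagonals, and its definition uses only tensor powers of chain complexes. It follows that bounded below ring spectra are differential graded algebras with a Frobenius structure. Over $\overline{\mathbb F}_p$, the perfect complexes with coherent Tate diagonals are exactly the finite $p$-complete spectra. We also show that the finite spectra form the terminal tensor category over the perfect complexes of abelian groups which admits Tate diagonals.}

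\section{Introduction}

This paper reconstructs the algebra of spectra from homological algebra. Shipley \cite{Sh} proved that differential graded algebras (DGAs) have the same homotopy theory as $H\bZ$-algebra spectra, and she deduced algebraic models for rational stable homotopy theories. Her theorem does not reach the sphere spectrum $\bS$, or any other ring spectrum with a nonzero $k$-invariant in its underlying spectrum. Every ring spectrum $B$ does have a DGA of chains $H\bZ\sm B$, however, and one can ask what further structure on this DGA remembers $B$. Descent data for $\bS\to H\bZ$ give a formal answer. They are phrased in terms of $H\bZ\sm H\bZ$, and so they presuppose spectra and their smash product. Here we give an answer which does not.

The starting point is the Tate diagonal $X\to (X^{\sm p})^{tC_p}$ of a spectrum $X$. Nikolaus and Scholze showed that it has no natural $\bZ$-linear analogue for chain complexes \cite[III.1.10]{NS}. The chains on a spectrum do inherit one, and this has been used to study the Hochschild homology of DGAs; see \cite{Kal,Law}. We show that this is the whole difference between spectra and chain complexes.

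Call a complex $M$ a \emph{Frobenius complex} at $p$ if it is equipped with equivalences
\[ \delta_V\colon M\xrightarrow{\ \simeq\ } M^{\otimes V}\qquad\text{modulo complexes induced from proper subgroups,} \]
one for each elementary abelian $p$-group $V$, which compose coherently along extensions of groups. A \emph{Frobenius structure} on a complex of abelian groups consists of such data at every prime, with two adjustments. The complex is placed in a family which Frobenius shifts, and a condition is imposed on mod $p$ homology. The precise definitions are \ref{def-frob} and \ref{def-int}.

\begin{theorem}\label{thm-int}
The functor $X\mapsto H\bZ\sm X$ lifts to a symmetric monoidal equivalence from the $\infty$-category of bounded below spectra to that of bounded below complexes of abelian groups with a Frobenius structure. The finite spectra correspond to the perfect complexes.
\end{theorem}

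There is no finite type hypothesis and no completion here. Arbitrary spectra are the ind-objects in finite spectra, so they too acquire an algebraic description. Since the equivalence is monoidal, it passes to rings.

\begin{corollary}\label{cor-ring}
Bounded below ring spectra are equivalent to bounded below DGAs with a multiplicative Frobenius structure. For a bounded below DGA $A$, the space of such structures on $A$ is the space of bounded below ring spectra $B$ with an equivalence of DGAs $H\bZ\sm B\simeq A$.
\end{corollary}

The same holds for algebras over any operad, and for modules; see Corollary~\ref{cor-alg}, which also gives a simpler criterion for a DGA to lift to the sphere. Over an algebraically closed field, perfect complexes need neither of the two adjustments.

\begin{theorem}\label{thm-k}
Let $k$ be an algebraically closed field of characteristic $p$. The functor $X\mapsto Hk\sm X$ is a symmetric monoidal equivalence from the bounded below $p$-complete spectra with finite total mod $p$ homology to the Frobenius complexes over $k$ with finite dimensional total homology.
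\end{theorem}

These results are proved in Section~\ref{sec-frob}, from propositions verified in the later sections. The models carry infinitely many coherences, as $E_\infty$-algebras do. They are equivalences of $\infty$-categories, and we do not construct Quillen equivalences. There is also a characterization of finite spectra which mentions only one diagonal for each prime.

By a \emph{tensor category} we mean a small stable symmetric monoidal $\infty$-category with exact product. A \emph{tensor functor} is an exact symmetric monoidal functor. A tensor category $\cC$ \emph{admits a Tate diagonal at $p$} if $X\mapsto X$ and $X\mapsto X^{\otimes p}$ are equivalent as tensor functors to the Verdier quotient of $\Fun(BC_p,\cC)$ by the induced objects. The finite spectra admit one, because they form the initial tensor category.

\begin{theorem}\label{thm-univ}
If a tensor category $\cC$ admits a Tate diagonal at every prime, then each tensor functor $\cC\to\Perf(\bZ)$ has a contractible space of lifts to a tensor functor from $\cC$ to finite spectra.
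\end{theorem}

The proof is independent of the other results and is given at the end of Section~\ref{sec-proof}.

The closest earlier work descends from Mandell's model of $p$-adic spaces by $E_\infty$-algebras over $\overline{\mathbb F}_p$ \cite{Man}; see \cite{BB} for coalgebras. Gill \cite{Gill} proved a stable version, in which cochains over $\overline{\mathbb F}_p$, as algebras over a stable operad, model bounded below $p$-complete spectra of finite type. Glasman and Lawson \cite{GL} study the corresponding ring of stable power operations. Theorem~\ref{thm-int} goes beyond Gill's theorem in that it is integral, it captures the smash product and hence ring spectra, and it needs no finiteness. For spaces, the integral cochain functor is faithful but not full \cite{ManZ}, and the integral models of Heuts \cite{Heu} and Yuan \cite{Yuan} take spectra as given.

Several of our tools come from elsewhere. Yuan \cite{Yuan} organized the higher Frobenius maps by Quillen's $Q$-construction, realizing a program of Nikolaus. Lemma~\ref{lem-AS} is a version of the exact sequence which Mandell \cite{Man} uses to compare the generalized and the ordinary Steenrod algebra. The description of operations by modular invariants and additive polynomials goes back to M\`ui, Singer, and Bisson and Joyal \cite{Mui,Sin,BJ}. Our use of Tits buildings follows \cite{KM,Webb,Rezk}. The idea that Frobenius lifts are descent data from $\bZ$ to a deeper base is due to Borger \cite{Bor}.

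\section{Frobenius complexes and spectra}\label{sec-frob}

In this section we define the algebraic categories, state three propositions about them, and deduce the main results. We write $D(R)$ for the derived $\infty$-category of a commutative ring $R$ and $\Perf(R)$ for the perfect complexes. We identify $D(R)$ with $HR$-modules and its monoids with DGAs, by \cite{Sh} and \cite[7.1.2.13, 7.1.4.6]{HA}, and from now on we write $R$ for $HR$. A superscript $+$ denotes bounded below objects, and $\Sp_p$ denotes the $p$-complete spectra with the completed smash product. Gradings are homological. We fix a prime $p$.

\subsection{Tate categories}
Let $V$ be a finite dimensional $\Fp$-vector space, viewed as a group. The complexes induced from proper subgroups generate a thick tensor ideal in $\Fun(BV,\Perf(R))$. Let $\cT_V(R)$ be the Verdier quotient. Thus $\cT_0(R)=\Perf(R)$.

Let $\cQ$ be Quillen's category of such vector spaces. A morphism $V'\to V$ in $\cQ$ is a subspace $U\subseteq V$ with a surjection $U\to V'$. To it we attach inflation from $V'$ to $U$, followed by tensor induction from $U$ to $V$.

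\begin{lemma}\label{lem-functor}
These operations make $V\mapsto\cT_V(R)$ a functor from $\cQ$ to tensor categories, naturally in $R$.
\end{lemma}

\begin{proof}
For a symmetric monoidal $\infty$-category $\cC$, pullback and fiberwise tensor product make $\Fun(-,\cC)$ a functor on those spans of groupoids whose forward leg is a finite covering \cite[Appendix C]{BH}. The spans $BV'\leftarrow BU\to BV$ compose as in $\cQ$. So it remains to see that each functor is exact modulo induced objects and preserves the ideal; we can then localize the whole diagram. For inflation this is clear.

Let $N$ denote tensor induction from $U$ to $V$. A cofiber sequence $X\to Y\to Z$ gives a finite filtration of $NY$ with associated graded $N(X\oplus Z)$. The outer layers are $NX$ and $NZ$. The others are sums indexed by proper nonempty subsets of $V/U$, and $V$ fixes no such subset. So $N$ becomes exact in $\cT_V(R)$. If $X$ is induced from $U'\subsetneq U$, then $NX$ is a sum indexed by the $U$-maps $V\to U/U'$, and $V$ fixes none of these either.
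\end{proof}

Let $R^{\tau V}$ be the $E_\infty$-ring of endomorphisms of the unit of $\cT_V(R)$. This is the proper Tate construction; see \cite{Yuan}. Its homotopy is $H^{-*}(V;R)$ with the Euler class of the reduced regular complex representation inverted. Indeed, the cone of this class lies in the ideal, and the class vanishes on proper subgroups. In particular $R^{\tau V}\simeq R\otimes_\bZ\bZ^{\tau V}$.

Let $\cD_V(R)$ be the $p$-completion of $\Ind\cT_V(R)$. Then $\cD_0(R)=D(R)^\wedge_p$. For $V\neq0$ the completion does nothing, since $p$ is a transfer from a proper subgroup.

\subsection{Frobenius complexes}
Let $\cJ$ be the category of filtered vector spaces
\[ V=V_0\supseteq V_1\supseteq\dots\supseteq V_s=0,\qquad s\geq 0. \]
A morphism $V'_\bullet\to V_\bullet$ is a monotone map $\alpha\colon[s']\to[s]$ with an isomorphism $V'\cong V_{\alpha(0)}/V_{\alpha(s')}$ which takes each $V'_i$ to $V_{\alpha(i)}/V_{\alpha(s')}$. This is the category of simplices of Waldhausen's $S_\bullet$-construction. Forgetting the filtration gives a functor $\cJ\to\cQ$. The \emph{type} of $V_\bullet$ is the sequence of numbers $r_i=\dim V_{i-1}/V_i$. We write $\Pi\subseteq\GL(V)$ for its stabilizer.

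\begin{definition}\label{def-frob}
The category of \emph{Frobenius complexes} over $R$ at $p$ is
\[ \Frob_p(R)=\lim_{V_\bullet\in\cJ}\cD_V(R). \]
For an automorphism $\theta$ of $R$, define $\Frob_p(R,\theta)$ in the same way, but follow tensor induction of index $p^d$ by extension of scalars along $\theta^d$.
\end{definition}

Formally, the twisted diagram is the restriction of a diagram on $\cQ\times B\bZ$ along the graph of $d\colon\cQ\to B\bZ$. An object of $\Frob_p(R)$ has an underlying $p$-complete complex $M$, and $\GL(V)$-equivariant equivalences $\delta_V\colon M\to M^{\otimes V}$ in $\cD_V(R)$. For each $U\subseteq V$ it has a homotopy
\[ \delta_V\simeq(\delta_U)^{\otimes V/U}\circ\delta_{V/U}, \]
and longer filtrations give higher homotopies. If $M$ is not perfect, its tensor powers are formed as ind-objects. Spectra play no part in the definition.

These categories are presentable, stable and symmetric monoidal. Colimits and tensor products are computed, and equivalences are detected, on underlying complexes. Write $\Gamma(M)$ for the spectrum of maps from the unit $\one$ to $M$. It is $p$-complete, and $\Gamma$ is right adjoint to a symmetric monoidal functor $X\mapsto X\sm\one$ on $\Sp_p$. The underlying complex of $X\sm\one$ is $(X\sm R)^\wedge_p$.

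Every object of $\cJ$ receives a map from the object with $s=0$. So each component $M_{V_\bullet}$ of a Frobenius complex lies in the localizing subcategory generated by the unit. We regard it as an $R^{\tau V}$-module, and then $\Gamma(M)=\lim_\cJ M_{V_\bullet}$.

\begin{assumptions}\label{stass}
The pair $(R,\theta)$, a ground ring $R_0$, and a ring $\Lambda$ with an automorphism $\phi$ are given by one of the following.
\begin{enumerate}
\item $R=\Lambda=k$ is an algebraically closed field of characteristic $p$, $R_0=\Fp$, $\theta$ is the identity and $\phi(\lambda)=\lambda^p$.
\item $R=\cO_p$ is the ring of locally constant functions $\bZ_p\to\bZ$, and $(\theta f)(a)=f(a+1)$. Here $R_0=\bZ$, $\Lambda=\cO_p/p$ and $\phi=\theta$.
\end{enumerate}
\end{assumptions}

In both cases $1-\phi$ is surjective with kernel $\Fp$. In the second case this holds because the partial sums of a function of period $p^m$ have period $p^{m+1}$ mod $p$.

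In both cases the maps $R^{\tau V'}\otimes_{R_0^{\tau V'}}R_0^{\tau V}\to R^{\tau V}$ are equivalences. It suffices to check this for $V'=0$. For $k$, tensor induction of index $p^d$ acts on scalars by the bijection $\phi^d$. The ring $\cO_p$ is a filtered colimit of finite products of copies of $\bZ$, and tensor induction fixes idempotents. Hence the rings $R^{\tau V}$ form a commutative monoid $E$ in $\Frob_p(R_0)$, and $\Frob_p(R,\theta)$ is the category of $E$-modules.

For $M$ in $\Frob_p(R_0)$, let $\overline M$ be its image in $\Frob_p(\Fp)$. Let $N=\overline H_*(M)$ be the homology of the complex underlying $\overline M$. Choose a generator $e_i$ of each group $\pi_i\Fp^{\tau C_p}=\widehat H^{-i}(C_p;\Fp)$, with $e_0=1$. The exact functor $(-)^{\otimes p}$, followed by $\delta_{C_p}^{-1}$, induces a map
\[ \rho_1\colon N\to N\otimes\widehat H^{-*}(C_p;\Fp),\qquad \rho_1(x)=\sum_{i\in\bZ}P_i(x)\otimes e_i. \]
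The operation $P_i$ lowers degrees by $i$.

\begin{definition}\label{def-solv}
Let $N^\fix$ consist of the $x\in N$ with $P_0x=x$ and $P_ix=0$ for all $i<0$. An object of $\Frob_p(\bZ)$ is \emph{normalized} if $N^\fix=N$. An object of $\Frob_p(R,\theta)$ is \emph{solvable} if $\Lambda\otimes N^\fix\to N$ is bijective. Write $\Frob^+_p(R,\theta)$ for the full subcategory of bounded below solvable objects.
\end{definition}

An $\cO_p$-module is a sheaf on $\bZ_p$. So an object of $\Frob_p(\cO_p,\theta)$ is a family of complexes $M_a$, for $a\in\bZ_p$, whose Tate diagonals have the form $M_a\simeq M_{a+1}^{\otimes p}$. The completed stalk at $0$ is a symmetric monoidal functor to $D(\bZ)^\wedge_p$ which preserves colimits.

\begin{definition}\label{def-int}
A \emph{Frobenius structure} on $M\in D(\bZ)^+$ consists, for each prime $p$, of an object of $\Frob^+_p(\cO_p,\theta)$ and an equivalence of its completed stalk at $0$ with $M^\wedge_p$. Complexes with a Frobenius structure form the category
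\[ \Frob^+=D(\bZ)^+\times_{\prod_pD(\bZ)^\wedge_p}\prod_p\Frob^+_p(\cO_p,\theta). \]
A \emph{multiplicative Frobenius structure} on a DGA is a lift to a monoid in $\Frob^+$.
\end{definition}

The solvable objects are closed under tensor products by Theorem~\ref{thm-local} below, so the last clause makes sense.

\subsection{Statements of results}
The first two propositions are proved at the end of Section~\ref{sec-tate}.

\begin{proposition}\label{prop-ops}
For any $E$-module the operations $P_i$ are $\phi$-semilinear. For a spectrum $X$ the object $X\sm\one$ of $\Frob_p(\bZ)$ is normalized, and $X\sm E$ is solvable with $\overline H_*(X\sm E)^\fix=H_*(X;\Fp)$. If $M\in\Frob_p(\bZ)$ is normalized, then $M\otimes E$ is solvable.
\end{proposition}

\begin{proposition}\label{prop-perf}
A Frobenius complex over $k$ with finite dimensional total homology is solvable.
\end{proposition}

The third is the main step. It is proved in Section~\ref{sec-proof}, using the calculation in Section~\ref{sec-acyclic}.

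\begin{proposition}\label{prop-key}
Let $M$ be a Frobenius complex over $\bZ$ or $\Fp$ such that $N=\overline H_*(M)$ is bounded below. Assume that $P_i=0$ for $i<0$, that $P_0$ is bijective, and that $1-P_0$ is surjective. Then $\Gamma(M)$ is bounded below, and the map from $\Gamma(M)$ to the underlying complex of $\overline M$ induces an isomorphism
\[ H_*(\Gamma(M);\Fp)\cong\ker(1-P_0)\subseteq N. \]
\end{proposition}

\begin{theorem}\label{thm-local}
Under the Standing assumptions~\ref{stass}, $X\mapsto X\sm E$ is a symmetric monoidal equivalence $\Sp_p^+\to\Frob_p^+(R,\theta)$, with inverse $\Gamma$.
\end{theorem}

\begin{proof}
The functor takes solvable values by Proposition~\ref{prop-ops}. Let $M$ be bounded below and solvable, so that $N=\Lambda\otimes N^\fix$. By semilinearity, $P_i=0$ for $i<0$ and $P_0=\phi\otimes1$. Proposition~\ref{prop-key} shows that $\Gamma(M)$ is bounded below with homology $N^\fix$. On $\overline H_*$ the counit $\Gamma(M)\sm E\to M$ is therefore the bijection $N^\fix\otimes\Lambda\to N$. So the counit is an equivalence. Taking $M=X\sm E$ shows that the unit $X\to\Gamma(X\sm E)$ is a mod $p$ homology isomorphism of bounded below $p$-complete spectra. So it too is an equivalence.
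\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-k}]
Combine Theorem~\ref{thm-local} with Proposition~\ref{prop-perf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-int}]
By Theorem~\ref{thm-local}, we must show that the symmetric monoidal functor
\[ \Sp^+\to D(\bZ)^+\times_{\prod_pD(\bZ)^\wedge_p}\prod_p\Sp_p^+ \]
is an equivalence. Given $(M,(X_p))$ in the target, form the pullback of spectra
\[ X=M\times_{\prod_pM^\wedge_p}\prod_pX_p. \]
If $M$ is $b$-connective, then so is every $X_p$, by the Hurewicz theorem. The fiber of $X\to M$ is $\prod_p(\tau_{\geq1}\bS\sm X_p)^\wedge_p$. This is bounded below, and its $n$th homotopy group is killed by the product of the orders of $\pi_1\bS,\dots,\pi_{n-b}\bS$. Thus $X$ is bounded below, and this construction is a right adjoint. Moreover $X\to M$ is a rational equivalence, and $X\to X_p$ is an equivalence mod $p$. It follows that the unit and the counit are equivalences rationally and mod every prime, as required. Finally, a bounded below spectrum is finite exactly when its integral chains are perfect.
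\end{proof}

\begin{remark}
The ring $\cO_p$ plays the part which $\overline{\mathbb F}_p$ plays in \cite{Man}, and it cannot be dropped from Theorem~\ref{thm-int}. In $\Frob_p(\bZ)$ the unit is the fiber of $1-\theta$ on $E$. Hence $\Gamma(\one)\simeq\bS^\wedge_p\vee\Sigma^{-1}\bS^\wedge_p$ there. We use $\cO_p$ rather than the Witt vectors of $\overline{\mathbb F}_p$ because it has a ring map to $\bZ$.
\end{remark}

\subsection{Extension to algebras and modules}
Corollary~\ref{cor-ring} is the associative case of part (1) below.

\begin{corollary}\label{cor-alg}
Let $\mathcal P$ be an operad in spaces.
\begin{enumerate}
\item Bounded below $\mathcal P$-algebras in spectra are equivalent to $\mathcal P$-algebras in $\Frob^+$, compatibly with the functors to $\mathcal P$-algebras in $D(\bZ)$.
\item For a bounded below ring spectrum $B$, the bounded below $B$-modules are equivalent to the modules in $\Frob^+$ over $\bZ\sm B$.
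\item A $\mathcal P$-algebra $A$ in $D(\bZ)^+$ has the form $\bZ\sm B$ for a $\mathcal P$-algebra $B$ in $\Sp^+$ if and only if each $A^\wedge_p$ underlies a normalized $\mathcal P$-algebra in $\Frob_p(\bZ)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{thm-int}. For (3) we use Proposition~\ref{prop-ops}. If $A\simeq\bZ\sm B$, then $B\sm\one$ is normalized. Conversely, let $M$ be a normalized algebra with underlying algebra $A^\wedge_p$. Then $M\otimes E$ is solvable, and its completed stalk at $0$ is $A^\wedge_p$. So $A$ lifts to $\Frob^+$, and (1) applies.
\end{proof}

Under Theorem~\ref{thm-int}, the right adjoint of the forgetful functor $\Frob^+\to D(\bZ)^+$ is the Eilenberg--Mac Lane functor. So the ring spectrum attached to a bounded below DGA in \cite{Sh} is the cofree DGA with Frobenius structure on it.

\section{Tate cohomology and additive polynomials}\label{sec-tate}

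Here we describe the homotopy groups of a Frobenius complex over $\Fp$ as a cobar complex. We then prove Propositions~\ref{prop-ops} and~\ref{prop-perf}. Formulas are written for odd $p$, with $H^*(BC_p;\Fp)$ generated by $x$ in degree two and $u$ in degree one. For $p=2$, give $x$ degree one and omit $u$ and all the $\tau_l$.

The dual Steenrod algebra $A_*$ is the free graded commutative algebra on the coefficients of
\[ f(x,u)=\Big(x+\sum_{l\geq1}\xi_lx^{p^l},\ u+\sum_{l\geq0}\tau_lx^{p^l}\Big), \]
with coproduct $(\Delta a)(f_1,f_2)=a(f_2\circ f_1)$ \cite{Mil}. Put $\xi_0=1$. Let $D_r^\pol$ be the quotient of $A_*$ in which only $\xi_1,\dots,\xi_r$ and $\tau_0,\dots,\tau_{r-1}$ survive, and let $D_r=D_r^\pol[\xi_r^{-1}]$. We call a point of $D_r$ an \emph{isogeny of degree $p^r$}. Composition of isogenies defines ring maps $\Delta\colon D_{r+r'}\to D_r\otimes D_{r'}$.

A character $\chi\in V^*$ pulls $(x,u)$ back to classes $(t_\chi,u_\chi)$. Let $\Fp[t]$ be the polynomial ring generated by the $t_\chi$, and put $c=\prod_{\chi\neq0}t_\chi$. Then
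\[ T(V):=\pi_*\Fp^{\tau V}=H^{-*}(V;\Fp)[c^{-1}]. \]
Let $A\subseteq V^*$ have dimension $r$. The Moore determinant of a basis of $A$ is a unit in $T(V)$. So there is a unique point $f_A$ of $D_r^\pol$ over $T(V)$ which kills $(t_\chi,u_\chi)$ for all $\chi\in A$. It is an isogeny, since its first coordinate is a unit multiple of $\prod_{\chi\in A}(x-t_\chi)$.

Let $T^+(V)\subseteq T(V)$ be the $\Fp[t]$-algebra generated by the coefficients $\tau_l$ of $f_{V^*}$. It is exterior on these $\GL(V)$-invariant classes, and $T(V)=T^+(V)[c^{-1}]$.

Now take $V_\bullet$ of type $(r_1,\dots,r_s)$ and put $A_i=(V/V_i)^*$. Then $f_{A_i}=f_i\circ f_{A_{i-1}}$, where $f_i$ is the isogeny of degree $p^{r_i}$ which kills the image of $A_i$ under $f_{A_{i-1}}$. We also need a monic form of this chain. Put $F_i(x)=\prod_{\chi\in A_i}(x-t_\chi)$. Rescaling the $x$-coordinate on the target of each $f_i$ by $F_i'(0)$ turns $f_i$ into $(g_i(x),u+h_i(x))$. Here $g_i$ is monic and $F_i=g_i\circ F_{i-1}$.

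\begin{lemma}\label{lem-inv}
The ring $T^+(V)^\Pi$ is the free graded commutative algebra on the non-leading coefficients of the $g_i$ and the coefficients of the $h_i$. The chain $(f_1,\dots,f_s)$ defines an isomorphism
\[ D_{r_1}\otimes\dots\otimes D_{r_s}\cong T(V)^\Pi. \]
For every vector space $W$, the higher cohomology of $\Pi$ in $W\otimes T(V)$ vanishes.
\end{lemma}

\begin{proof}
This is classical; compare \cite{Mui,KM}. Let $G\subseteq\Fp[t]^\Pi$ be generated by the coefficients of the $g_i$. The $t_\chi$ are the roots of $F_s$, so $\Fp[t]$ is integral over $G$. Since $G$ has $\dim V$ generators, it is polynomial on them. The Galois group of $F_s$ over the fraction field of $G$ acts linearly on the roots and preserves each $A_i$, so it equals $\Pi$. As $G$ is normal, $G=\Fp[t]^\Pi$.

The second coordinate of $f_{V^*}$ is $u+\sum_ih_i(F_{i-1}(x))$. So the coefficients of the $h_i$ are invariant, and they differ from the $\tau_l$ by a unitriangular matrix over $\Fp[t]$. This proves the first claim. Inverting $c=\prod_ig_i'(0)$ and undoing the rescaling gives the second. Finally, a point of $\Fp[t][c^{-1}]$ in a field is an injective homomorphism from $V^*$ to that field. Thus $\Pi$ acts freely, and the last claim is Galois descent.
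\end{proof}

The object $V_\bullet$ has $s+1$ \emph{vertices}, the morphisms to it from the object with $s=0$. The $i$th vertex acts by $M\mapsto M^{\otimes V/V_i}$ and gives an $E_\infty$-map $v_i\colon\Fp\to\Fp^{\tau V}$. Together these give a map $\Fp^{\sm(s+1)}\to\Fp^{\tau V}$, natural on $\cJ$.

\begin{lemma}\label{lem-vertices}
On homotopy groups this is the map $A_*^{\otimes s}\to T(V)$ which classifies $(f_1,\dots,f_s)$.
\end{lemma}

\begin{proof}
The $i$th factor of $A_*^{\otimes s}$ classifies the series which carries $v_{i-1}(x,u)$ to $v_i(x,u)$ in the $\Fp^{\tau V}$-cohomology of $BC_p$. So we must show that $v_i(x,u)=f_{A_i}(v_0(x,u))$. By inflation we may assume $s=i=1$. Put $r=\dim V$, and suppress $v_0$.

Let $Y$ be a finite complex. In $\cT_V(\Fp)$ the diagonal $C_*(Y)\to C_*(Y)^{\otimes V}$ is the equivalence given by exactness. This is because both sides preserve finite colimits in $Y$ and the map is the identity for a point. So for $y\in H^n(Y;\Fp)$, the class $v_1(y)$ is the Steenrod power
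\[ \mathrm{St}(y)\in H^{np^r}(BV\times Y;\Fp) \]
multiplied by a unit of $T(V)$ which depends only on $n$. Apply this to the skeleta of $BC_p$. For degree reasons $\mathrm{St}(x)$ has degree at most $p^r$ in $x$, and $\mathrm{St}(u)$ has degree less than $p^r$ in $x$. Thus $v_1(x,u)$ is a point of $D_r^\pol$.

Substituting $(t_\chi,u_\chi)$ for $(x,u)$ restricts these classes to the graph of $\chi$ in $V\times C_p$. The classes are pulled back from the wreath product $C_p^V\rtimes V$, where the graph becomes a complement to $C_p^V$. All complements are conjugate, because $H^1(V;\Fp[V])=0$. On the standard complement the classes vanish, because $x$ and $u$ vanish at the base point. Hence $v_1(x,u)=f_{V^*}(x,u)$ by uniqueness.
\end{proof}

\begin{definition}
A \emph{$D$-comodule} is a graded vector space $N$ with maps $\rho_r\colon N\to N\otimes D_r$ such that $\rho_0=1$ and $(\rho_r\otimes1)\rho_{r'}=(1\otimes\Delta)\rho_{r+r'}$. Its \emph{cobar complex} is the cosimplicial object
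\[ C^s(N)=\prod_{r_1,\dots,r_s\geq0}N\otimes D_{r_1}\otimes\dots\otimes D_{r_s}. \]
The first coface applies $\rho$, the inner cofaces apply $\Delta$, and the last coface appends $1$. Let $C_{\leq r}(N)$ be the quotient formed by the factors with $r_1+\dots+r_s\leq r$.
\end{definition}

Since each $D_r$ is a ring, $D$-comodules have tensor products. Every right $A_*$-comodule is a $D$-comodule. A graded vector space $W$ with an endomorphism $\psi$ gives a $D$-comodule $W_\psi$ with $\rho_r(w)=\psi^r(w)\otimes1$.

Consider a diagram of spectra $M$ on $\cJ$. Let $\Gamma_r(M)$ be its limit over the objects with $\dim V\leq r$, so that $\lim_\cJ M=\lim_r\Gamma_r(M)$. The functor from $\cJ$ to the simplex category is fibered in groupoids. Hence
\begin{equation}\label{eq-tot}
\Gamma_r(M)=\Tot\Big([s]\mapsto\prod_{r_1+\dots+r_s\leq r}(M_{V_\bullet})^{h\Pi}\Big).
\end{equation}

\begin{proposition}\label{prop-cobar}
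For $M\in\Frob_p(\Fp)$, the homology $N$ of the underlying complex is a $D$-comodule, with $\rho_1$ as in Section~\ref{sec-frob}, and the following hold.
\begin{enumerate}
\item The cosimplicial spectrum in \eqref{eq-tot} has homotopy groups $C_{\leq r}(N)$.
\item The functor $M\mapsto N$ preserves tensor products. It takes $X\sm\one$ to the $A_*$-comodule $H_*(X;\Fp)$.
\item $\Gamma_r(M)$ lies in the thick subcategory of spectra generated by $\Fp$-modules, and $\Gamma_r(X\sm M)\simeq X\sm\Gamma_r(M)$ for all spectra $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
The zeroth vertex identifies $\pi_*M_{V_\bullet}$ with $N\otimes T(V)$, equivariantly. By Lemma~\ref{lem-inv} the homotopy fixed point spectral sequence collapses, giving
\[ \pi_*(M_{V_\bullet})^{h\Pi}=N\otimes D_{r_1}\otimes\dots\otimes D_{r_s}. \]
For $M=\one$ these rings are localizations of quotients of $A_*^{\otimes s}$. By Lemma~\ref{lem-vertices} the cosimplicial maps are then determined by those of the cobar complex of $A_*$, and they are as claimed. For general $M$, define $\rho_r$ by the vertex $1$ of the filtration $V\supseteq0$ with $\dim V=r$. All the cosimplicial maps are compatible with the module structure over $C(\Fp)$, and all generating maps except the first coface preserve the zeroth vertex. This gives (1) and the comodule identities.

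Part (2) follows from the K\"unneth theorem and the map $X\sm\Fp^{\sm(s+1)}\to X\sm\Fp^{\tau V}$. The normalized cochains of $C_{\leq r}(N)$ are the factors with all $r_i>0$, so they vanish for $s>r$. Thus the totalization is finite. Its terms are $\Fp$-modules and preserve sums in $M$, which gives (3).
\end{proof}

We next recover the Steenrod algebra. Note that $D_1^\pol$ is exactly the part of $D_1$ in degrees $\geq0$.

\begin{lemma}\label{lem-steenrod}
Let $N$ be a bounded below $D$-comodule with $P_i=0$ for $i<0$ and with $\psi=P_0$ bijective. There is an isomorphism of $D$-comodules $N\otimes A_*\cong N_\psi\otimes A_*$ which commutes with the maps to $N$ given by the counit of $A_*$.
\end{lemma}

\begin{proof}
The map $\Delta\colon D_r\to D_{r-1}\otimes D_1$ is given by
\[ \xi_l\mapsto\xi_l\otimes1+\xi_{l-1}^p\otimes\xi_1,\qquad \tau_l\mapsto\tau_l\otimes1+\xi_l\otimes\tau_0, \]
where $\xi_r=\tau_{r-1}=0$ in $D_{r-1}$. It induces an injection $D_r^\pol/\xi_r\to D_{r-1}\otimes(D_1^\pol/\xi_1)$, which becomes an isomorphism after inverting $\xi_{r-1}$. So if $y$ has a pole along $\xi_r$, then $\Delta y$ has a pole along $1\otimes\xi_1$. As $\rho_1$ lands in $N\otimes D_1^\pol$, it follows that $\rho_r$ lands in $N\otimes D_r^\pol$ for every $r$.

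Now evaluate the factor $D_1^\pol$ at the identity in the comodule identities for $(r,1)$ and $(1,r)$. This shows that the image of $\rho_{r+1}$ in $N\otimes D_r^\pol$ equals both $\rho_r\psi$ and $(\psi\otimes1)\rho_r$. So the maps $\rho_r\psi^{-r}$ are compatible. Since $N$ is bounded below, they define an $A_*$-coaction $\rho$ which commutes with $\psi$. The required isomorphism is $n\otimes a\mapsto\rho(n)(1\otimes a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-ops}]
The comodule of $\overline E$ is $\Lambda_\phi$. The action $\Lambda_\phi\otimes N\to N$ is a comodule map, which gives semilinearity. In an $A_*$-comodule we have $N=N^\fix$, so $X\sm\one$ is normalized. If $N=N^\fix$, then on $N\otimes\Lambda_\phi$ the negative operations vanish and $P_0=1\otimes\phi$. So its fixed part is $N\otimes1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-perf}]
We may assume $N\neq0$. In $T(C_p)$ we have $\xi_1=-t^{1-p}$ and $\tau_0=-u/t$. So every monomial of negative degree in $D_1$ has a positive exponent of $t$. In a homogeneous $k$-basis of $N$, the map $\rho_1$ is a matrix $\rho(t,u)$ over $k\otimes T(C_p)$. It is invertible because $\delta_{C_p}$ is an equivalence. Let $a$ be the largest exponent of $t$ in this matrix, and let $\rho'$ be the result of applying $\phi$ to its coefficients.

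The matrix of $(\rho_1\otimes1)\rho_1$ depends only on the composite of the two isogenies. Factor the isogeny which kills $(t_1,0)$ and $(t_2,u)$ in the two evident ways. This gives
\[ \rho(t_1,0)\,\rho'(t_2',u)=\rho(t_2,u)\,\rho'(t_1',-ut_1/t_2), \]
where $t_2'=t_2-t_2^p/t_1^{p-1}$ and $t_1'=t_1-t_1^p/t_2^{p-1}$. Define the degree of such a matrix as the largest $t_2$-degree of its coefficients in $k(t_1,t_2)$. The two outer factors and their inverses have degree at most $0$. So the two inner factors have the same degree. These degrees are $pa$ and $a$. Hence $a=0$, and $P_i=0$ for $i<0$.

The entries of $\rho(t,0)$ are now polynomials in $t^{-1}$. Its determinant is a unit and is homogeneous of degree zero, so it is the determinant of the constant term. Thus $P_0$ is a $\phi$-semilinear bijection. By Lang's theorem $k\otimes\ker(1-P_0)\to N$ is bijective.
\end{proof}

\section{The cobar complex of the dual Steenrod algebra}\label{sec-acyclic}

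This section is purely algebraic. Its purpose is the following calculation.

\begin{proposition}\label{prop-acyclic}
Let $\psi$ be an endomorphism of $W$ with $1-\psi$ surjective, and let $W^\psi$ be the kernel of $1-\psi$. For $s<r$, the group $H^s(C_{\leq r}(W_\psi\otimes A_*))$ is $W^\psi\otimes1$ if $s=0$, and is zero otherwise.
\end{proposition}

We exhaust the cobar complex by subcomplexes with bounded poles and identify their cohomology with $\Ext$ groups. The first lemma will let us truncate these subcomplexes. The internal grading plays no role here, and we ignore it.

For an $\Fp[\GL(V)]$-module $F$ with $\dim V=r$, consider the cosimplicial group
\[ K^s(F)=\prod_{r_1+\dots+r_s=r}F^\Pi. \]
Its inner cofaces are inclusions of invariants. An outer coface is the identity when it inserts $r_i=0$, and is zero otherwise. The kernel of $C_{\leq r}(N)\to C_{\leq r-1}(N)$ is $K(N\otimes T(V))$.

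\begin{lemma}\label{lem-building}
The cohomology of $K(F)$ is concentrated in degree $r$.
\end{lemma}

\begin{proof}
This follows from \cite{KM,Webb}; we recall the argument. The cases $r\leq1$ are clear. Otherwise the normalized complex is $\Hom_{\GL(V)}(L,F)$, where $L$ is the augmented mod $p$ chain complex of the Tits building of $V$, shifted up by two. By the Solomon--Tits theorem $L$ has homology only in degree $r$.

Let $G$ be a Sylow $p$-subgroup of $\GL(V)$. For $1\neq H\subseteq G$, the $H$-fixed part of the building is contracted by $U\supseteq U^H\subseteq V^H$. So the union of these fixed parts is $G$-contractible. Collapsing it shows that $L$ is $G$-homotopy equivalent to a bounded complex of free $\Fp[G]$-modules. That complex splits, because it has only one homology group and free modules are also injective. So $\Hom_G(L,F)$ has cohomology only in degree $r$. By transfer, $\Hom_{\GL(V)}(L,F)$ is a retract of it.
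\end{proof}

Next we drop the normalization of the linear coefficient. Let $B_m$ be the free graded commutative algebra on the coefficients of
\[ \Big(\sum_{0\leq l\leq m}a_lx^{p^l},\ u+\sum_{0\leq l<m}\tau_lx^{p^l}\Big), \]
with $a_m$ inverted. Let $B_\infty$ be the corresponding algebra for power series, with nothing inverted. Setting the higher coefficients to zero gives maps $B_\infty\to B_m$.

Give $a_l$ and $\tau_l$ \emph{source weight} $p^l$. Give $a_l$ \emph{target weight} $1$ and $\tau_l$ target weight $0$. These weights record the effect of rescaling $x$ in the source and in the target. The part $B_m(j,i)$ of source weight $j$ and target weight $i$ is finite dimensional, also for $m=\infty$. Composition gives maps
\[ \Delta\colon B_{m+m'}(j,i)\to\bigoplus_hB_m(j,h)\otimes B_{m'}(h,i). \]
Their duals define two $\Fp$-linear categories with object set $\bZ$, whose morphisms from $i$ to $j$ are
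\[ \cB(i,j)=\bigoplus_{m\geq0}B_m(j,i)^*,\qquad \cU(i,j)=B_\infty(j,i)^*. \]
The maps $B_\infty\to B_m$ give a functor $\pi\colon\cB\to\cU$. By a module we mean a covariant linear functor to vector spaces.

The space $B_1(i,i)$ is spanned by $a_0^i$ if $i\geq0$, and is zero if $i<0$. Let $P^0\in\cB(i,i)$ be the dual basis element in the first case and zero in the second. In both cases $\pi(P^0)$ is the identity.

\begin{lemma}\label{lem-AS}
For each $i$ there is an exact sequence of $\cB$-modules
\[ 0\to\cB(i,-)\xrightarrow{\ 1-P^0\ }\cB(i,-)\xrightarrow{\ \pi\ }\cU(i,-)\to0. \]
\end{lemma}

\begin{proof}
Precomposition with $P^0$ is dual to a map $\sigma\colon B_{m+1}(j,i)\to B_m(j,i)$. To compute $\sigma$, substitute
\[ a_l\mapsto a_l+\beta a_{l-1}^p,\qquad\tau_l\mapsto\tau_l, \]
with $a_{-1}=a_{m+1}=\tau_m=0$ on the right, and take the coefficient of $\beta^0$. Since $P^0$ raises $m$, the map $1-P^0$ is injective. Its cokernel at $j$ is the colimit of the duals of the tower $(B_m(j,i),\sigma)$.

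On polynomials, $\sigma$ sets $a_{m+1}$ and $\tau_m$ to zero. For large $m$ the polynomials in $B_m(j,i)$ form a copy of $B_\infty(j,i)$. Also $\sigma$ preserves the number $q$ of exterior factors. So it suffices to fix $i,j,q$ and to show that, for large $m$, a fixed power of $\sigma$ takes everything to polynomials.

We first locate the variables in a monomial $a_m^{-n}y$, where $n>0$ and $y$ involves only indices less than $m$. Here $y$ has $i+n+q$ factors. Comparing source weights gives
\[ j+np^m\leq(i+n+q)p^{m-1}. \]
So $n\leq|i|+|j|+q$, and $y$ has at most $\kappa=2|i|+|j|+2q$ factors.

Choose $\gamma\geq1$ with $p^\gamma>\kappa+|j|$, and let $m>(\kappa+1)\gamma+\kappa$. One of the intervals $[\nu\gamma,(\nu+1)\gamma)$ with $0\leq\nu\leq\kappa$ contains no index of a factor. The part of the monomial above this interval has source weight divisible by $p^{(\nu+1)\gamma}$. That weight has absolute value at most $|j|+\kappa p^{\nu\gamma}$, so it is zero. Thus the numbers $p^l$, for the factors of $y$ above the interval, add up to $np^m$. By carrying, a sum of at most $\kappa$ powers of $p$ whose least term is $p^l$ has $p$-adic valuation less than $l+\kappa$. Hence all these indices exceed $m-\kappa$.

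So for large $m$ every monomial is a polynomial in \emph{low} variables, of index less than $\kappa\gamma$, times a monomial of source weight zero in \emph{high} variables, of index greater than $m-\kappa$. For a monomial without a pole the high part is $1$.

Call $m-l$ the \emph{depth} of a high variable of index $l$ in $B_m$, and write $b_d=a_{m-d}$. The substitution takes low variables to low variables. It lowers the depth of each $\tau_l$, and it sends
\[ b_0\mapsto\beta b_0^p,\qquad b_d\mapsto b_{d-1}+\beta b_d^p\quad(d\geq1). \]
Suppose the high variables in $z$ have depth at most $d$, where $d\geq1$. Then the same holds for $\sigma^ez$ with $e\geq1$. Moreover $\sigma^ez$ contains no $\tau_l$ of depth $d$, and it contains $b_d$ only with exponents divisible by $p^e$. These exponents lie between $0$ and $\kappa$. So $\sigma^\gamma z$ involves only depths less than $d$. After $\kappa\gamma$ steps every high part is a power of $b_0$ of source weight zero, and so equals $1$.
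\end{proof}

Define a $\cU$-module $J_h$ by $J_h(i)=B_\infty(h,i)=\cU(i,h)^*$. Then
\[ \Hom_\cU(L,W\otimes J_h)=\Hom(L(h),W), \]
so $W\otimes J_h$ is injective. For $n\geq0$ let $L_n\subseteq J_n$ be the one dimensional submodule spanned by $a_0^n\in J_n(n)$. Let $W_\psi\otimes J_h$ be the $\cB$-module on which $b\in B_m(j,i)^*$ acts by $\psi^m\otimes\pi(b)$.

\begin{lemma}\label{lem-ext}
If $1-\psi$ is surjective, then $\Ext^s_\cB(L_n,W_\psi\otimes J_h)$ is $W^\psi$ for $s=0$ and $h=n$, and is zero otherwise.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-AS}, $\Ext^*_\cB(\cU(i,-),W_\psi\otimes J_h)$ is the cohomology of the map $1-\psi$ on $W\otimes J_h(i)$. So it is concentrated in degree zero, where it equals $\Hom_\cU(\cU(i,-),W^\psi\otimes J_h)$. Resolve $L_n$ by sums of modules $\cU(i,-)$. We find that the groups in question are $\Ext^s_\cU(L_n,W^\psi\otimes J_h)$, and the second argument is injective.
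\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-acyclic}]
The bar resolution computes $\Ext^*_\cB(L_n,W_\psi\otimes J_{n+w})$ by a cosimplicial group $C_{n,w}$. In degree $s$ this is the product, over all $(r_1,\dots,r_s)$, of the groups
\begin{equation}\label{eq-bar}
\bigoplus_{i_0,\dots,i_{s-1}}W\otimes B_\infty(n+w,i_0)\otimes B_{r_1}(i_0,i_1)\otimes\dots\otimes B_{r_s}(i_{s-1},i_s),\qquad i_s=n.
\end{equation}
The sum is finite, because $i_0\geq0$ and because $B_m(j,i)\neq0$ implies $j\leq p^m(i+1)$. Setting $a_0=1$ and $a_l=\xi_l$ is compatible with $\Delta$. It embeds $C_{n,w}$ as a subcomplex of $C(W_\psi\otimes A_*)$.

We identify the terms of this subcomplex with invariants. Give $\xi_l$ weight $p^l-1$ and $\tau_l$ weight $p^l$, so that $B_m(j,i)$ lands in weight $j-i$. Under Lemma~\ref{lem-inv} this agrees with the $\GL(V)$-invariant grading of $T(V)$ in which $t_\chi$ has weight $-1$ and $u_\chi$ has weight $0$.

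The sum of the spaces $B_{r_1}(i_0,i_1)\otimes\dots\otimes B_{r_s}(i_{s-1},n)$ consists of functions on chains of $s$ maps. They are the functions which are unchanged by rescaling the intermediate $x$-coordinates and have degree $n$ under rescaling the last one. Every chain is made monic by a unique such rescaling. For the chain $(f_1,\dots,f_s)$, the last scale factor is $F_s'(0)=c$. By Lemma~\ref{lem-inv} the sum is therefore $c^{-n}T^+(V)^\Pi$. So \eqref{eq-bar} is $F_{n,w}(V)^\Pi$ for the $\GL(V)$-module
\[ F_{n,w}(V)=\bigoplus_iW\otimes B_\infty(n+w,i)\otimes\big(c^{-n}T^+(V)\big)_{\text{weight }i-n}. \]

Let $C_{n,w,\leq r}$ be the image of $C_{n,w}$ in $C_{\leq r}(W_\psi\otimes A_*)$. As $r$ varies these form a tower of surjections with limit $C_{n,w}$, and the kernels are the complexes $K(F_{n,w}(V))$. By Lemma~\ref{lem-building},
\[ H^s(C_{n,w,\leq r})=H^s(C_{n,w})\qquad\text{for }s<r. \]
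By Lemma~\ref{lem-ext} this is $W^\psi\otimes1$ for $s=w=0$, and is zero otherwise.

Finally, $B_\infty(n+w,i)\subseteq A_*$ is spanned by the monomials of weight $n+w-i$ with at most $i$ factors $\xi_l$. So the modules $F_{n,w}(V)$ increase with $n$, and their union is the weight $w$ part of $W\otimes A_*\otimes T(V)$. The products in $C_{\leq r}$ are finite. Hence $C_{\leq r}(W_\psi\otimes A_*)=\bigoplus_w\bigcup_nC_{n,w,\leq r}$, and the proposition follows.
\end{proof}

\section{Proof of Proposition~\ref{prop-key}}\label{sec-proof}

We first reduce from $\bZ$ to $\Fp$. The reason this works is that Frobenius kills the ideal $p\bZ$ in Tate cohomology.

\begin{lemma}\label{lem-nil}
For $M\in\Frob_p(\bZ)$, the map $\Gamma(M)\to\Gamma(\overline M)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $I_V$ be the fiber of $\bZ^{\tau V}\to\Fp^{\tau V}$. It is a free $\bZ^{\tau V}$-module on the inflation $\iota$ of the generator $p\in p\bZ=I_0$. We claim that a morphism of $\cQ$ which involves a proper subspace $U\subsetneq V$ kills $\iota$.

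Precomposed with inflation from $0$, such a morphism acts by $(-)^{\otimes V/U}$. This factors through the morphism $0\to C_p$ given by $(-)^{\otimes p}$, so it suffices to treat that one. Use naturality for the square of rings formed by the two maps $\bZ[y]\to\bZ$, with $y\mapsto0$ and $y\mapsto p$, and the reductions to $\Fp$. On $\pi_0$ of the fibers, it gives the map $y\bZ[y]\to p\bZ$ at $V=0$ and the map $y\Fp[y]\to p\bZ/p^2\bZ$ at $V=C_p$. The $p$th tensor power sends $y$ to $y^p$. So it sends $\iota$ to the class of $p^p$, which is zero. This proves the claim.

The fiber of $M\to\overline M$, as a diagram on $\cJ$, is $M'_{V_\bullet}=M_{V_\bullet}\otimes_{\bZ^{\tau V}}I_V$. Its limit is $p$-complete, so it suffices to show that $\lim_\cJ(M'/p)=0$. Along the morphisms which preserve the zeroth vertex, $\iota$ identifies $M'/p$ with $\overline M$. By the claim, the first coface is zero on homotopy groups when $r_1>0$. When $r_1=0$ it is inverse to a codegeneracy. So for $M'/p$ the cosimplicial spectrum in \eqref{eq-tot} has homotopy groups $C_{\leq r}(N_\psi)$, with $N=\overline H_*(M)$ and $\psi=0$.

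For $\psi=0$ the comodule $N_\psi$ is a retract of $N_\psi\otimes A_*$. By Proposition~\ref{prop-acyclic}, the homotopy of $\Gamma_r(M'/p)$ is concentrated in cosimplicial filtration $r$. The maps in the tower $\Gamma_r(M'/p)$ are therefore zero on homotopy groups, and the limit vanishes.
\end{proof}

The next lemma is a form of Bousfield's theory of nilpotent resolutions \cite{Bou}.

\begin{lemma}\label{lem-tower}
Let $(Y_r)$ be a tower of spectra in the thick subcategory generated by $\Fp$-modules. Put $H=\lim_r(\Fp\sm Y_r)$. Assume that $H$ is bounded below, and that the maps between the cofibers of $H\to\Fp\sm Y_r$ are zero on homotopy groups. Then $Y=\lim_rY_r$ is bounded below and $\Fp\sm Y\simeq H$.
\end{lemma}

\begin{proof}
The maps between the cofibers are $\Fp$-linear, so they are null. Hence
\begin{equation}\label{eq-pro}
X\sm H\simeq\lim_r(X\sm\Fp\sm Y_r)\qquad\text{for every spectrum }X.
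\end{equation}
Let $I$ be the fiber of $\bS\to\Fp$, which is connective. Let $S_n$ be the cofiber of $I^{\sm n}\to\bS$. It has a finite filtration with layers $I^{\sm j}\sm\Fp$. Every $X$ in the given thick subcategory satisfies $X\simeq\lim_n(S_n\sm X)$. So $Y=\lim_nZ_n$, where $Z_n=\lim_r(S_n\sm Y_r)$.

By \eqref{eq-pro}, $Z_n$ has a finite filtration with layers $I^{\sm j}\sm H$. Thus the $Z_n$ are uniformly bounded below, and $Y$ is bounded below. Applying \eqref{eq-pro} to each layer also gives $\Fp\sm Z_n\simeq\lim_r(\Fp\sm S_n\sm Y_r)$. The spectrum $\Fp$ has finite skeleta, so smashing with it preserves limits of uniformly bounded below towers. Therefore
\[ \Fp\sm Y\simeq\lim_n\lim_r(S_n\sm\Fp\sm Y_r)\simeq\lim_r(\Fp\sm Y_r)=H.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
By Lemma~\ref{lem-nil} we may assume $M\in\Frob_p(\Fp)$. Put $\psi=P_0$ and $Y_r=\Gamma_r(M)$ for $r\geq2$. By Proposition~\ref{prop-cobar} and Lemma~\ref{lem-steenrod}, there is a finite spectral sequence
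\[ E_2^s(r)=H^s(C_{\leq r}(N_\psi\otimes A_*))\Longrightarrow\pi_*\Gamma_r(\Fp\sm M)=H_*(Y_r;\Fp), \]
natural in $r$. By Proposition~\ref{prop-acyclic}, $E_2^0(r)=N^\psi$, and the only other nonzero line is $s=r$. The one possible differential is $d_r$. It vanishes by comparison with the spectral sequence for $r+1$, in which its target is zero. So there are exact sequences
\[ 0\to E_2^r(r)\to H_*(Y_r;\Fp)\to N^\psi\to0. \]
The maps in the tower are the identity on the right. They are zero on the left, since filtration $r+1$ vanishes in $H_*(Y_r;\Fp)$. So Lemma~\ref{lem-tower} applies with $\pi_*H=N^\psi$. It shows that $\Gamma(M)$ is bounded below with homology $N^\psi$.

The map from this homology to $N$ is the edge map to $N\otimes A_*$ followed by the counit. By Lemma~\ref{lem-steenrod} it is the inclusion of $N^\psi$.
\end{proof}

It remains to prove the universal property. The argument is a categorical form of the fact that Frobenius kills derivations.

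\begin{proof}[Proof of Theorem~\ref{thm-univ}]
For an $E_\infty$-ring $R$, let $Y(R)$ be the space of tensor functors $\cC\to\Perf(R)$. We must show that $Y(\bS)\to Y(\bZ)$ is an equivalence.

Fix $p$ and write $R^t=R^{tC_p}$. The functors $M\mapsto M$ and $M\mapsto M^{\otimes p}$ on $\Perf(R)$ land in the thick subcategory generated by the unit of the idempotent completed Tate category. That subcategory is $\Perf(R^t)$. The two functors are extension of scalars along the canonical map and along the Tate-valued Frobenius $\varphi\colon R\to R^t$ of \cite[IV.1]{NS}. Both functors are natural in the tensor category. So the Tate diagonal of $\cC$ gives a homotopy between the two induced maps $Y(R)\to Y(R^t)$.

Take the trivial square zero extension $R=\Fp\oplus\Sigma^n\Fp$ with $n\geq1$, graded in weights $0$ and $1$. The Tate diagonal of graded spectra is lax symmetric monoidal and multiplies weights by $p$ \cite[Appendix A]{AMMN}. So $\varphi$ is a map from a graded $E_\infty$-ring in weights $0$ and $p$ to one in weights $0$ and $1$. It factors through the truncation of its source to weights at most $1$, which is $\Fp$. Hence the canonical map $Y(R)\to Y(R^t)$ factors through $Y(\Fp)$ up to homotopy.

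Fix $\omega\in Y(\Fp)$. Let $F$ and $F^t$ be the fibers of $Y(R)\to Y(\Fp)$ and $Y(R^t)\to Y(\Fp^t)$ over $\omega$ and its image. Both maps have sections, which provide base points. We have shown that $F\to F^t\to Y(R^t)$ is null. The second map has trivial kernel on each $\pi_i$, because of the section. So $F\to F^t$ is trivial on each $\pi_i$, including $\pi_0$.

On the other hand, put $R'=\Fp\times_{\Fp^t}R^t=\Fp\oplus\Sigma^n\Fp^t$, and let $F'$ be the fiber of $Y(R')\to Y(\Fp)$. The map $F\to F^t$ factors through $F'$. Since $\Fp\to\Fp^t$ splits as a map of modules, $F\to F'$ has a retraction. The functor from $\Perf(R')$ to the pullback of the three categories of perfect modules is fully faithful, so $F'\to F^t$ is an inclusion of components. Thus $F\to F^t$ is injective on each $\pi_i$, and $F$ is contractible. We conclude that $Y(\Fp\oplus\Sigma^n\Fp)\simeq Y(\Fp)$.

On connective $E_\infty$-rings, $\Perf$ preserves pullbacks of maps which are surjective on $\pi_0$, and it preserves limits of Postnikov towers \cite[16.2, 19.2]{SAG}. So $Y$ does too. Pulling back along $\bZ\to\Fp$ gives $Y(\bZ\oplus\Sigma^n\Fp)\simeq Y(\bZ)$. Induction on the order then gives $Y(\bZ\oplus\Sigma^nG)\simeq Y(\bZ)$ for every finite abelian group $G$ and every $n\geq1$. For $n\geq1$ the map $\tau_{\leq n}\bS\to\tau_{\leq n-1}\bS$ is a pullback of $\bZ\to\bZ\oplus\Sigma^{n+1}\pi_n\bS$ \cite[7.4.1]{HA}, and $\pi_n\bS$ is finite. Hence $Y(\bS)=\lim_nY(\tau_{\leq n}\bS)\simeq Y(\bZ)$.
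\end{proof}

\begin{thebibliography}{AMMN}

\bibitem[AMMN]{AMMN} B. Antieau, A. Mathew, M. Morrow and T. Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem[BB]{BB} T. Bachmann and R. Burklund, \emph{$E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem[BH]{BH} T. Bachmann and M. Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).

\bibitem[BJ]{BJ} T. Bisson and A. Joyal, \emph{$Q$-rings and the homology of the symmetric groups}, Contemp. Math. 202 (1997).

\bibitem[Bor]{Bor} J. Borger, \emph{$\Lambda$-rings and the field with one element}, arXiv:0906.3146.

\bibitem[Bou]{Bou} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem[Gi]{Gill} M. S. Gill, \emph{Stabilizations of $\mathbb E_\infty$ operads and $p$-adic stable homotopy theory}, arXiv:2012.08941.

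\bibitem[GL]{GL} S. Glasman and T. Lawson, \emph{Stable power operations}, arXiv:2002.02035.

\bibitem[He]{Heu} G. Heuts, \emph{Goodwillie approximations to higher categories}, arXiv:1510.03304.

\bibitem[Ka]{Kal} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, arXiv:math/0611623.

\bibitem[KM]{KM} N. Kuhn and S. Mitchell, \emph{The multiplicity of the Steinberg representation of $GL_n\mathbb F_q$ in the symmetric algebra}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem[La]{Law} T. Lawson, \emph{Unwinding the relative Tate diagonal}, arXiv:2002.02034.

\bibitem[Lu1]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lu2]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Ma1]{Man} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001).

\bibitem[Ma2]{ManZ} M. Mandell, \emph{Cochains and homotopy type}, Publ. Math. IH\'ES 103 (2006).

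\bibitem[Mi]{Mil} J. Milnor, \emph{The Steenrod algebra and its dual}, Ann. of Math. 67 (1958).

\bibitem[Mu]{Mui} H. M\`ui, \emph{Modular invariant theory and cohomology algebras of symmetric groups}, J. Fac. Sci. Univ. Tokyo 22 (1975).

\bibitem[NS]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Re]{Rezk} C. Rezk, \emph{Rings of power operations for Morava $E$-theories are Koszul}, arXiv:1204.4831.

\bibitem[Sh]{Sh} B. Shipley, \emph{$H\mathbb Z$-algebra spectra are differential graded algebras}, Amer. J. Math. 129 (2007).

\bibitem[Si]{Sin} W. Singer, \emph{Invariant theory and the lambda algebra}, Trans. Amer. Math. Soc. 280 (1983).

\bibitem[We]{Webb} P. Webb, \emph{A split exact sequence of Mackey functors}, Comment. Math. Helv. 66 (1991).

\bibitem[Yu]{Yuan} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023).

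\end{thebibliography}

\end{document}
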